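\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.05in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathbb{S}^{m+1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bn}{\overline{\nabla}}
\newcommand{\bD}{\overline{\Delta}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Yau's conjecture for minimal hypersurfaces with spread normals]{Yau's first eigenvalue conjecture for minimal hypersurfaces with spread normals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C42, 58J50}
\keywords{minimal hypersurfaces in the sphere, first eigenvalue, Yau's conjecture, equidistribution}

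\begin{abstract}
Let $\Sigma$ be a closed embedded minimal hypersurface of $\Sp$. Suppose that most of $\Sigma$ can be cut into pieces of diameter at most $r(m)$, on each of which the mean of $\ip{\nu(x)}{\nu(y)}^2$ is at most $1/2$. We prove that
$$\lambda_1(\Sigma)=m$$
and that the coordinate functions span the first eigenspace. No symmetry and no bound on curvature, volume or topology is assumed. In particular, Yau's conjecture holds for all but finitely many terms of any equidistributed sequence. We also prove it for desingularizations of great spheres with at least three independent normals, and of Clifford tori sharing a Hopf fibration. The main step is a spectral convergence theorem, obtained from Reilly's formula and a two-point maximum principle.
\end{abstract}

\maketitle

\section{Introduction.}

Throughout, $m\ge2$ and $\Sigma$ is a closed embedded minimal hypersurface of the unit sphere $\Sp\subset\R^{m+2}$, with unit normal $\nu$, second fundamental form $A$ and volume $|\Sigma|$. We write $0=\lambda_0(\Sigma)<\lambda_1(\Sigma)\le\cdots$ for the eigenvalues of its Laplacian $\Delta$. The coordinate functions have eigenvalue $m$, and Yau \cite{Yau} conjectured that $\lambda_1(\Sigma)=m$. Kusner and Wang \cite{KuW} conjectured further that they span the first eigenspace.

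Choi and Wang \cite{CW} proved $\lambda_1(\Sigma)\ge m/2$, and the inequality is strict \cite{BB}. Duncan, Sire and Spruck \cite{DSS} estimated the gap in terms of $\Lambda=\max_\Sigma|A|$, and Jim\'enez, Tapia Chinchay and Zhou \cite{JTZ} improved their estimate to
\begin{equation}\label{JTZ}
\lambda_1(\Sigma)>\frac m2+\frac{m(m+1)}{32(12\Lambda+m+11)^2+8}.
\end{equation}
See \cite{Yu,Zhao} for later bounds depending on the curvature. The sharp value is known for isoparametric hypersurfaces \cite{TY}, more generally when $|A|$ is constant \cite{Chen}, and for several families of symmetric surfaces (see for instance \cite{CS,Pig}). A general proof has been proposed by Zeng (see the discussion in \cite{Chen}), but the recent literature treats the conjecture as open.

We obtain the sharp value in a regime where the curvature is large, so that \eqref{JTZ} is close to $m/2$. Let $r,\theta\in(0,1)$. We call $\Sigma$ \emph{$(r,\theta)$-spread} if it contains finitely many disjoint measurable sets $P$ of positive volume, with total volume at least $(1-r)|\Sigma|$, each of which has Euclidean diameter at most $r$ and satisfies
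\begin{equation}\label{spread}
\frac1{|P|^2}\int_P\int_P\ip{\nu(x)}{\nu(y)}^2\,dS(x)\,dS(y)\le\theta .
\end{equation}
The left side equals $1$ when all the normals are parallel, and $\frac1{m+1}$ when they are uniformly distributed in an $(m+1)$-dimensional space. Our main result is the following.

\begin{thm}\label{main}
For each $\theta\in(0,1)$ there is $r=r(m,\theta)>0$ such that every $(r,\theta)$-spread closed embedded minimal hypersurface $\Sigma\subset\Sp$ has the following properties.
\begin{enumerate}[\rm(i)]
\item $\lambda_1(\Sigma)>\frac m2\bigl(1+\sqrt{1-\theta}\bigr)$.
\item If $\theta<\frac12+\frac1{m+2}$, then
\begin{equation}\label{Y}
\lambda_1(\Sigma)=m,\ \text{ and the coordinate functions span the first eigenspace.}
\end{equation}
\item For any $\theta<1$, \eqref{Y} holds provided that the means of each $1$-Lipschitz function over $\Sigma$ and over $\Sp$ differ by at most $r$.
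\end{enumerate}
\end{thm}

Theorem \ref{main} follows from a result on the whole spectrum. Given a sequence $\Sigma_j$, let $\mu_j=dS/|\Sigma_j|$, regarded as a measure on $\Sp$. We say that $\Sigma_j$ has \emph{limit} $(\mu,N)$ if
$$\mu_j\to\mu\qquad\text{and}\qquad(\nu\otimes\nu)\,\mu_j\to N\mu$$
weakly as measures. A limit always exists along a subsequence, and $N(x)$ is a nonnegative symmetric tensor of trace one on $T_x\Sp$. Bars will indicate operators of $\Sp$, $dV$ is its volume measure, $h:k=\tr(hk)$, and $|\cdot|$ is the Hilbert--Schmidt norm. Put
$$Lu=\bD u-N:\bn^2u,\qquad \cE(u)=\int\bigl(|\bn u|^2-N(\bn u,\bn u)\bigr)d\mu .$$
Let $\lambda_k(L)$, $k\ge0$, be the min-max values of $\cE(u)/\int u^2d\mu$ over the $(k+1)$-dimensional subspaces of $C^\infty(\Sp)$.

\begin{thm}\label{spec}
Let $\Sigma_j\subset\Sp$ be closed embedded minimal hypersurfaces with limit $(\mu,N)$, and suppose that $|N|^2\le\theta<1$ $\mu$-almost everywhere. Then $\lambda_k(\Sigma_j)\to\lambda_k(L)$ for every $k$.
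\end{thm}

Call the sequence \emph{equidistributed} if $\mu$ is the normalized volume of $\Sp$ and $N=\bar g/(m+1)$. Marques, Neves and Song \cite{MNS} established this behaviour, on average along a sequence, for generic metrics.

\begin{cor}\label{equi}
If $\Sigma_j$ is equidistributed, then $\lambda_k(\Sigma_j)\to\frac m{m+1}\lambda_k(\Sp)$ for every $k$, and $\Sigma_j$ satisfies \eqref{Y} for all large $j$.
\end{cor}

The same method applies when the curvature concentrates along a set of codimension one in $\Sigma$.

\begin{thm}\label{desing}
Let $\Sigma_j\subset\Sp$ be closed embedded minimal hypersurfaces converging as varifolds, with multiplicity one, to $M=M_1\cup\dots\cup M_k$. Suppose that either
\begin{enumerate}[\rm(a)]
\item the $M_i$ are distinct great spheres whose normals span a space of dimension at least three, or
\item $m=2$ and the $M_i$ are the Clifford tori lying over distinct great circles under a Hopf fibration.
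\end{enumerate}
Then $\Sigma_j$ satisfies \eqref{Y} for all large $j$.
\end{thm}

\begin{rem}
Kapouleas and Wiygul \cite{KaW} constructed sequences desingularizing $k\ge2$ Clifford tori which meet at equal angles along two polar circles, with or without the torus equidistant from those circles. These tori lie over $k$ great circles through the poles of $\mathbb S^2$ and over the equator. Hence \eqref{Y} holds for all terms of large genus in each of their sequences.
\end{rem}

\begin{rem}
We do not prove Yau's conjecture in full. The radius $r(m,\theta)$ comes from a compactness argument and is not explicit. We also do not construct spread hypersurfaces. They would arise, for example, from fine desingularizations of large, well distributed families of great spheres or Clifford tori.
\end{rem}

The paper has two further sections. In Section \ref{s2} we estimate the eigenvalues of the limit objects, and we prove the theorems above assuming that eigenfunctions of $\Sigma_j$ pass to the limit (Theorems \ref{cpt1} and \ref{cpt2}).

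Section \ref{s3} proves this compactness. The difficulty is that an eigenfunction could take different values on sheets lying very close to each other, or could live on a negligible fraction of the volume. Weak convergence detects neither behaviour. We exclude both by a H\"older estimate in the \emph{ambient} distance, valid whenever the averaged normal projection satisfies
\begin{equation}\label{avg}
s(s-\Delta)^{-1}(\nu\otimes\nu)\le(1-\delta)I\quad\text{at every point of }\Sigma
\end{equation}
for a suitable $s$. Reilly's formula allows us to deduce this pointwise condition from weak convergence.

Several of the tools have antecedents. The use of Reilly's formula is due to Choi and Wang, and Chen \cite{Chen} applies it, as we do, to single-layer potentials. The $L^2$ theory of $L$ follows Cordes and Talenti \cite{Cor,Tal}. The two-point argument is of Ishii--Lions type \cite{IL}, and the choice of frames in Lemma \ref{frames} is related to Neel's couplings on minimal surfaces \cite{Neel}. Applying a Poincar\'e inequality to the derivatives of a function, as in Proposition \ref{const}, is a familiar device in convexity; see \cite{CFM}.

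\section{First eigenvalue estimates via the limit operator}\label{s2}

In this section we prove the results of the introduction, assuming Theorems \ref{cpt1} and \ref{cpt2}. We write $n=m+1$.

\begin{lem}\label{limspread}
If $\Sigma_j$ is $(r_j,\theta)$-spread with $r_j\to0$ and has limit $(\mu,N)$, then $|N|^2\le\theta$ $\mu$-a.e.
\end{lem}

\begin{proof}
The left side of \eqref{spread} is the squared norm of the mean of $\nu\otimes\nu$ over $P$. So, if $h$ is a continuous symmetric matrix function with modulus of continuity $w$,
$$\Bigl|\int h:(\nu\otimes\nu)\,d\mu_j\Bigr|\le\sqrt\theta\int|h|\,d\mu_j+2w(r_j)+r_j\max|h|.$$
In the limit, $|\int h:N\,d\mu|\le\sqrt\theta\int|h|\,d\mu$ for all such $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spec}]
By Theorem \ref{cpt1}, $\mu=\rho\,dV$ with $\rho\in L^2$ and $\rho>0$ a.e. Restricting smooth functions to $\Sigma_j$ therefore gives $\limsup\lambda_k(\Sigma_j)\le\lambda_k(L)$.

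Now take any subsequence, and choose mutually orthogonal eigenfunctions for the eigenvalues $\lambda_0(\Sigma_j),\dots,\lambda_k(\Sigma_j)$, each with maximum modulus one. By Theorem \ref{cpt1}, along a further subsequence the eigenvalues converge to numbers $\lambda^0\le\dots\le\lambda^k$, and the eigenfunctions converge uniformly to nonzero functions $u_i\in H^2\cap C^0$ with $Lu_i=-\lambda^iu_i$. These are orthogonal in $L^2(\mu)$.

The Gagliardo--Nirenberg inequality gives $H^2\cap L^\infty\subset W^{1,4}$, so $u_iu_l\in H^2$. The identity $\int L(u_iu_l)\,d\mu=0$ of Theorem \ref{cpt1} says that the bilinear form of $\cE$ satisfies
$$\cE(u_i,u_l)=\frac{\lambda^i+\lambda^l}2\int u_iu_l\,d\mu .$$
Since $\rho\in L^2$, both $\cE(u)$ and $\int u^2d\mu$ are continuous on $W^{1,4}$. Approximating the $u_i$ by smooth functions, we obtain $\lambda_k(L)\le\lambda^k$.
\end{proof}

\begin{prop}\label{cordes}
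Suppose that $|N|^2\le\theta<1$ a.e. Let $u\in H^2(\Sp)$ be nonconstant, with $Lu=-\lambda u$ and $0\le\lambda\le m$. Then $\lambda>\frac m2(1+\sqrt{1-\theta})$. If $\theta<\frac12+\frac1{m+2}$, then $u$ is the sum of a constant and a linear function.
\end{prop}

\begin{proof}
Put $a=\lambda/m$, and denote trace-free parts by a circle. The equation reads
$$\frac mn(\bD u+nau)=N^\circ:(\bn^2u)^\circ,\qquad |N^\circ|^2\le\theta-\frac1n .$$
Let $u_k$ be the component of $u$ in the spherical harmonics of degree $k$, whose eigenvalue is $\ell_k=k(k+m)$. Bochner's formula
\begin{equation}\label{bochner}
\int|\bn^2u|^2dV=\int\bigl((\bD u)^2-m|\bn u|^2\bigr)dV
\end{equation}
gives $\int|(\bn^2u)^\circ|^2dV=\frac mn\sum\ell_k(\ell_k-n)\|u_k\|_2^2$. Consequently
\begin{equation}\label{modes}
\sum_{k\ge0}\bigl[(\ell_k-na)^2-\kappa\,\ell_k(\ell_k-n)\bigr]\|u_k\|_2^2\le0,\qquad \kappa=\frac{n\theta-1}m<\theta .
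\end{equation}
The brackets with $k=0,1$ are nonnegative.

Let $a_0=\frac12(1+\sqrt{1-\theta})<1$. We have the identity
$$(\ell-na_0)^2-\theta\ell(\ell-n)=\bigl(\sqrt{1-\theta}\,\ell-na_0\bigr)^2 .$$
If $a\le a_0$, it shows that every bracket with $k\ge1$ is positive, so $u$ would be constant. Hence $a>a_0$.

The condition $\theta<\frac12+\frac1{m+2}$ is equivalent to $\kappa<\frac{m+3}{2m+4}=1-n/\ell_2$. As $a\le1$, it makes every bracket with $k\ge2$ positive.
\end{proof}

When $\mu$ is uniform, no threshold on $\theta$ is needed.

\begin{prop}\label{const}
Suppose that $\mu$ is the normalized volume of $\Sp$, that $|N|^2\le\theta<1$, and that $\lambda=\lambda_1(L)\le m$. Let $u\in H^2$ satisfy $Lu=-\lambda u$ and $\cE(u)=\lambda\int u^2d\mu$. If $u$ is orthogonal to the constants and to the linear functions, then $u=0$.
\end{prop}

\begin{proof}
All integrals are with respect to $\mu$. Suppose $u\ne0$. Then $a=\lambda/m>1/2$ by Proposition \ref{cordes}. Define
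$$B=\bn^2u+au\,\bar g,\qquad Z(x)=\bn u(x)+au(x)\,x\in\R^{m+2}.$$
The equation for $u$ says that $\tr B=N:B$. For a linear function $f=\ip\xi x$ we have $\int\ip Z\xi=(n+a)\int uf=0$. So the components $Z_i\in H^1$ of $Z$ have mean zero, and the definition of $\lambda_1(L)$ gives
\begin{equation}\label{poinc}
\lambda\int\bigl(|\bn u|^2+a^2u^2\bigr)\le\sum_i\cE(Z_i).
\end{equation}
Since $dZ(v)=Bv-(1-a)\ip{\bn u}v\,x$,
$$\sum_i\cE(Z_i)=\int\bigl(|B|^2-N:B^2\bigr)+(1-a)^2\lambda\int u^2 .$$
As $N\ge0$ has trace one, $N:B^2\ge(N:B)^2=(\tr B)^2$. Moreover, by \eqref{bochner},
$$\int\bigl(|B|^2-(\tr B)^2\bigr)=(2\lambda-m)\int|\bn u|^2-n\lambda a\int u^2 .$$
Substituting in \eqref{poinc}, we find
$$(m-\lambda)\int|\bn u|^2+\lambda(na+2a-1)\int u^2\le0,$$
which is impossible.
\end{proof}

Observe that if \eqref{Y} fails, then $\Sigma$ has a first eigenfunction which is orthogonal to the constants and to the linear functions, and its eigenvalue is at most $m$.

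\begin{proof}[Proof of Theorem \ref{main}]
Suppose that one of the assertions fails for a sequence $\Sigma_j$ with $r_j\to0$. By Lemma \ref{limspread} we may assume that $\Sigma_j$ has a limit with $|N|^2\le\theta$. Take first eigenfunctions $\varphi_j$ with $\max|\varphi_j|=1$. In cases (ii) and (iii), take them orthogonal to the linear functions.

By Theorems \ref{spec} and \ref{cpt1}, a subsequence converges uniformly to some $u\neq0$ in $H^2\cap C^0$ with $Lu=-\lambda u$, where $\lambda=\lim\lambda_1(\Sigma_j)=\lambda_1(L)\le m$. As in the proof of Theorem \ref{spec}, $\cE(u)=\lambda\int u^2d\mu$. The orthogonality relations pass to the limit in $L^2(\mu)$. In cases (i) and (ii) this contradicts Proposition \ref{cordes}. In case (iii) the measure $\mu$ is uniform, and it contradicts Proposition \ref{const}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{equi}]
Here $\cE(u)=\frac mn\int|\bn u|^2d\mu$, so Theorem \ref{spec} gives the first assertion. In particular $\lambda_{m+3}(\Sigma_j)\to2m(m+2)/(m+1)>m$. For large $j$ the $m+2$ coordinate functions are linearly independent on $\Sigma_j$, so they account for $\lambda_1,\dots,\lambda_{m+2}$.
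\end{proof}

For Theorem \ref{desing} we use an elementary lemma. The inequality it yields for unions of great spheres is a case of Minkowski's quadratic inequality; compare \cite{SvH}.

\begin{lem}\label{equator}
Let $d\ge1$, let $E=\mathbb S^d\cap\xi^\perp$, and let $f\in H^1\cap C^0(\mathbb S^d)$ have mean zero over $E$. Then $\int_{\mathbb S^d}(|\nabla f|^2-d\,f^2)\ge0$. If equality holds, $f$ is the sum of a linear function and a multiple of $|\ip\xi x|$.
\end{lem}

\begin{proof}
Let $f_0$ be the average of $f$ under the orthogonal maps fixing $\xi$. The decomposition $f=f_0+(f-f_0)$ is orthogonal for the quadratic form. The function $f-f_0$ has mean zero, and $\lambda_1(\mathbb S^d)=d$ with linear eigenfunctions. The function $f_0$ vanishes on $E$, and each hemisphere has first Dirichlet eigenvalue $d$, with eigenfunction $|\ip\xi x|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{desing}]
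Suppose that \eqref{Y} fails along a subsequence. Theorem \ref{cpt2} gives a nonzero continuous function $\varphi$ on $M$, of class $H^1$ on each $M_i$, orthogonal on $M$ to the constants and the linear functions, with
\begin{equation}\label{rayl}
\int_M|\nabla\varphi|^2\le m\int_M\varphi^2 .
\end{equation}
It suffices to show that $\varphi$ is linear.

(a) Write $M_i=\Sp\cap\xi_i^\perp$ and $q_i(f)=\int_{M_i}(|\nabla f|^2-mf^2)$. The set $I_i=\{t\in\R:q_i(\varphi-t)\ge0\}$ is a compact interval. By Lemma \ref{equator}, the mean $t_{il}$ of $\varphi$ over $M_i\cap M_l$ belongs to $I_i\cap I_l$. Intervals which meet pairwise have a common point $t$. Then
$$0\le\sum_iq_i(\varphi-t)=\sum_iq_i(\varphi)-mt^2|M| .$$
By \eqref{rayl}, $t=0$ and $q_i(\varphi)=0$ for every $i$. If $c_i$ is the mean of $\varphi$ over $M_i$, it follows that $I_i$ has endpoints $0$ and $2c_i$. Also $\sum c_i=0$.

Suppose that $c_i>0>c_l$. Then $t_{il}=0$. By the equality case of Lemma \ref{equator}, $\varphi|_{M_i}$ is a linear function plus a nonzero multiple of $|\ip{\xi_l}x|$, so its singular set is exactly $M_i\cap M_l$. The same holds with $l$ replaced by any $h$ such that $c_h\le0$. For these $h$ we get $M_i\cap M_h=M_i\cap M_l$, that is, $\xi_h\in\operatorname{span}(\xi_i,\xi_l)$. For $c_h>0$ we argue in the same way on $M_l$. So all the normals lie in a plane, contrary to the hypothesis.

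Hence every $c_i$ vanishes, and $q_i(\varphi)=0$ gives $\varphi=\ip{v_i}x$ on $M_i$ for some vector $v_i$. By continuity $v_i-v_l\in\operatorname{span}(\xi_i,\xi_l)$, so the lines $v_i+\R\xi_i$ meet pairwise. Such lines are concurrent or coplanar, and the hypothesis excludes the latter. Thus $\varphi$ is linear.

(b) Let $\varphi_0$ be the average of $\varphi$ along the Hopf fibres, and let $\varphi_1=\varphi-\varphi_0$. This decomposition is orthogonal for both sides of \eqref{rayl}. The function $\varphi_0$ has mean zero on $M$ and descends to a union of great circles in the unit sphere $\mathbb S^2$, and the Hopf map doubles horizontal lengths. Lemma \ref{equator} with $d=1$ and the argument with intervals give a number $t$ such that
$$\int_M|\nabla\varphi_0|^2\ge4\int_M(\varphi_0-t)^2\ge4\int_M\varphi_0^2 .$$
The function $\varphi_1$ has mean zero on each $M_i$, and the Clifford torus satisfies \eqref{Y}. So \eqref{rayl} forces $\varphi_0=0$ and $\varphi=\ip{v_i}x$ on $M_i$. The intersection $M_i\cap M_l$ consists of two polar great circles, which span $\R^4$. Therefore all the $v_i$ coincide.
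\end{proof}

\section{Compactness of eigenfunctions via a two-point estimate.}\label{s3}

We now prove Theorems \ref{cpt1} and \ref{cpt2}. Nothing from Section \ref{s2} is used except Bochner's formula \eqref{bochner}. We begin with two estimates valid for every $\Sigma$.

For $s>0$ let $R_s=(s-\Delta)^{-1}$ on $\Sigma$. This operator is self-adjoint and preserves positivity, and $sR_s1=1$. For a measure $\zeta$ on $\Sp$, let $\|\zeta\|$ be its norm in the dual $H^{-1}$ of $H^1(\Sp)$, so that $\|\zeta\|^2=\ip\zeta{(1-\bD)^{-1}\zeta}$.

\begin{lem}\label{resolvent}
Let $s\ge1$ and $g\in C^\infty(\Sigma)$, and let $h$ be a smooth symmetric tensor on $\Sp$. Then
$$\|(R_sg)\,dS\|\le2\|g\,dS\|,\qquad\Bigl|\int_\Sigma h(\nu,\nu)\,R_sg\,dS\Bigr|\le C(h)\|g\,dS\|,$$
where $C(h)$ does not depend on $\Sigma$.
\end{lem}

\begin{proof}
The hypersurface $\Sigma$ bounds two domains $\Omega_1,\Omega_2$, with outer normals $\nu_1=-\nu_2$. Put $f=R_sg$ and $w=(1-\bD)^{-1}(f\,dS)$. This single-layer potential is continuous, and its restrictions $w_i$ to $\overline{\Omega}_i$ are smooth. They satisfy $\bD w_i=w_i$, and $\bn w_1-\bn w_2=f\nu_1$ on $\Sigma$. Since $\Sigma$ is minimal, Reilly's formula \cite{Rei} states that
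$$\int_{\Omega_i}\bigl((\bD w_i)^2-|\bn^2w_i|^2-m|\bn w_i|^2\bigr)dV=\int_\Sigma\Bigl(A_{\nu_i}(\nabla w,\nabla w)+2\frac{\partial w_i}{\partial\nu_i}\Delta w\Bigr)dS .$$
The terms with $A$ cancel in the sum over $i$. With $J^2=\sum_i\int_{\Omega_i}|\bn^2w_i|^2dV$, we get
$$-2\int_\Sigma w\Delta f\,dS=J^2+\int(m|\bn w|^2-w^2)\,dV .$$
Now $\int_\Sigma fw\,dS=\|w\|_{H^1}^2=\|f\,dS\|^2$. Since $s\ge1$, it follows that
$$\|f\,dS\|^2+J^2\le2\int_\Sigma gw\,dS\le2\|g\,dS\|\,\|f\,dS\| .$$
Thus $\|f\,dS\|\le2\|g\,dS\|$ and $J\le\|g\,dS\|$. The divergence theorem on the two domains gives
$$\int_\Sigma h(\nu,\nu)f\,dS=\sum_i\int_{\Omega_i}\bigl(h:\bn^2w_i+\ip{\operatorname{div}h}{\bn w_i}\bigr)dV,$$
and the second estimate follows.
\end{proof}

Let $k_t(x,y)$ be the heat kernel of $\Sigma$. The first part of the next lemma is a standard consequence of monotonicity; compare \cite{CLY,Hui}.

\begin{lem}\label{growth}
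For every Euclidean ball $B_r$ and all $x,y\in\Sigma$,
$$\int_{\Sigma\cap B_r}k_t(x,\cdot)\,dS\le C(m,t)r^m,\qquad k_t(x,y)\le C(m,t),\qquad\frac{|\Sigma\cap B_r|}{|\Sigma|}\le C(m)r^m .$$
Moreover, if signed measures on $\Sp$ satisfy a uniform bound $|\zeta_j|(B_r)\le Cr^m$ and converge weakly, then they converge in $H^{-1}$.
\end{lem}

\begin{proof}
Fix $y\in\R^{m+2}$, and let $z=x-y$ and $\Phi_t(x)=t^{-m/2}e^{-|z|^2/4t}$. The mean curvature vector of $\Sigma$ in $\R^{m+2}$ is $-mx$, so
$$(\partial_t-\Delta)\Phi_t=\Bigl(\frac{|z^\perp|^2}{4t^2}-\frac{m\ip x{z^\perp}}{2t}\Bigr)\Phi_t\ge-\frac{m^2}4\Phi_t .$$
By the maximum principle, $e^{t\Delta}\Phi_{r^2}\le e^{m^2t/4}\Phi_{r^2+t}\le e^{m^2t/4}t^{-m/2}$. Since $\Phi_{r^2}\ge e^{-1/4}r^{-m}$ on $B_r(y)$, this is the first bound. The second follows by letting $r\to0$, and the third by averaging the first over $x$.

The kernel of $(1-\bD)^{-1}$ is continuous off the diagonal and is bounded by $C|x-y|^{1-m}$. Let $\zeta$ be the weak limit, which obeys the same growth bound. The part of the kernel supported in $\{|x-y|<\epsilon\}$ contributes at most $C\epsilon$ to $\|\zeta_j-\zeta\|^2$. The contribution of the remaining continuous kernel tends to zero.
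\end{proof}

In the next two results, $\Sigma_j$ has limit $(\mu,N)$ with $|N|^2\le\theta<1$.

\begin{lem}\label{density}
We have $\mu=\rho\,dV$ with $\rho\in L^2$ and $\rho>0$ a.e. The operator $1-L:H^2\to L^2$ is invertible, and $\int Lw\,d\mu=0$ for all $w\in H^2$.
\end{lem}

\begin{proof}
First let $N'$ be any measurable field of nonnegative tensors of trace one with $|N'|^2\le\theta$, and let $L'$ be the corresponding operator. By \eqref{bochner}, $T=N':\bn^2(1-\bD)^{-1}$ has norm at most $\sqrt\theta$ on $L^2$. So
$$(1-L')^{-1}=(1-\bD)^{-1}(1+T)^{-1}:L^2\to H^2$$
exists, with norm at most $C(m,\theta)$. It preserves positivity. For smooth $N'$ this is the maximum principle, since $N'\le\sqrt\theta\,\bar g$. In general, approximate $N'$ a.e.\ by smooth fields obtained by averaging over rotations; then the Neumann series converge strongly.

By minimality,
\begin{equation}\label{restr}
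\Delta\psi=\bD\psi-\bn^2\psi(\nu,\nu)\quad\text{on }\Sigma_j,\qquad\psi\in C^\infty(\Sp).
\end{equation}
Hence $\int L\psi\,d\mu=0$. Average $\mu$ and $N\mu$ over rotations, using a smooth positive approximate identity on $SO(m+2)$. This gives smooth measures $\rho_\epsilon dV$ and $N_\epsilon\rho_\epsilon dV$ with $\rho_\epsilon>0$, $|N_\epsilon|^2\le\theta$ and $\int(L_\epsilon\psi)\rho_\epsilon\,dV=0$. For smooth $f$ and $w=(1-L_\epsilon)^{-1}f$,
$$\int f\rho_\epsilon\,dV=\int w\rho_\epsilon\,dV\le\|w\|_{H^1}\|\mu\|\le C\|f\|_2,$$
since $\|\mu\|<\infty$ by Lemma \ref{growth}. So $\mu=\rho\,dV$ with $\rho\in L^2$, and $\int Lw\,d\mu=0$ for $w\in H^2$ by density.

Let $E=\{\rho=0\}$, and define $N=\bar g/(m+1)$ on $E$. The function $w=(1-L)^{-1}1_E$ is nonnegative, and $\int w\,d\mu=\mu(E)=0$. Therefore $w$, and hence also $\bn^2w$, vanishes a.e.\ outside $E$. It follows that $w-\frac m{m+1}\bD w=1_E$ a.e.\ on $\Sp$. If $E$ had positive volume, $w$ would be positive everywhere, a contradiction.
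\end{proof}

We can now pass from weak convergence to a bound at every point.

\begin{prop}\label{uniform}
Let $s\ge1$, let $h$ be a smooth symmetric tensor on $\Sp$, and suppose that $h:N\le\beta$ a.e. Then the functions $u_j=sR_s\bigl(h(\nu,\nu)\bigr)$ on $\Sigma_j$ satisfy $\limsup_j\max u_j\le\beta$.
\end{prop}

\begin{proof}
Pass to a subsequence realizing the upper limit. Let $x_j$ be a maximum point of $u_j$, fix $t,\epsilon>0$, and put $\pi_j=k_t(x_j,\cdot)\,dS$. Since $|\Delta u_j|\le2s\max|h|$,
\begin{equation}\label{u1}
u_j(x_j)\le\int u_j\,d\pi_j+2ts\max|h| .
\end{equation}
By Lemma \ref{growth}, a further subsequence of $\pi_j$ converges in $H^{-1}$ to a probability measure $\pi$.

There is a smooth $g\ge0$ with $\int g\,d\mu=1$ and $\|\pi-g\mu\|<\epsilon$. To see this, approximate $\pi$ by a smooth positive density $p$. By Lemma \ref{density}, $\min(p/\rho,k)\,\rho\to p$ in $L^2$ as $k\to\infty$. It remains to mollify $\min(p/\rho,k)$ and normalize.

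Apply the self-adjointness of $R_s$ and the second estimate of Lemma \ref{resolvent} to the density of $\pi_j-g\mu_j$. Since $g\mu_j\to g\mu$ in $H^{-1}$, for large $j$ we get
\begin{equation}\label{u2}
\Bigl|\int u_j\,d\pi_j-\int u_jg\,d\mu_j\Bigr|\le sC(h)\|\pi_j-g\mu_j\|\le sC(h)\epsilon .
\end{equation}
Let $b\le\beta$ be a smooth function. Then $sR_sb\le\beta$, and the first estimate of Lemma \ref{resolvent} gives
$$\int u_jg\,d\mu_j\le\beta\int g\,d\mu_j+2s\|g\|_{H^1}\bigl\|(h(\nu,\nu)-b)\mu_j\bigr\| .$$
By Lemma \ref{growth} the last norm tends to $\|(h:N-b)\mu\|$. This is arbitrarily small when $b$ is a mollification of $h:N$. Hence $\limsup\int u_jg\,d\mu_j\le\beta$. Combine this with \eqref{u1} and \eqref{u2}, and let $\epsilon,t\to0$.
\end{proof}

Next comes the linear algebra for the two-point argument. Given a unit vector $e$ and vectors $Y_1,\dots,Y_m$, write
$$p=\sum_i\ip{Y_i}e^2,\qquad q=\sum_i|Y_i|^2-p .$$

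\begin{lem}\label{frames}
There are $\gamma\in(0,1)$ and $C$, depending only on $m$, with the following property. Let $x,y\in\Sp$ with $0<d=|x-y|\le1$, let $e=(x-y)/d$, and let $\Pi\subset T_x\Sp$ and $\Pi'\subset T_y\Sp$ be hyperplanes. Then there are orthonormal bases $u_i$ of $\Pi$ and $v_i$ of $\Pi'$, and numbers $\sigma,\tau\in[\frac12,\frac32]$, such that the vectors $Y_i=\sigma u_i-\tau v_i$ satisfy
$$q\le(1-\gamma)p+Cd^2 .$$
\end{lem}

\begin{proof}
Transport $\Pi'$ parallelly to $T_x\Sp$, and replace $e$ by its normalized projection to $T_x\Sp$. This changes $\sqrt p$ and $\sqrt q$ by $O(d)$. So it suffices to achieve
\begin{equation}\label{flat}
p-q\ge\frac p{72m^2}
\end{equation}
when $\Pi$, $\Pi'$ and $e$ lie in the same space $\R^{m+1}$.

Choose unit normals $\nu,\nu'$ of $\Pi,\Pi'$ making angles $\beta,\beta'\in[0,\pi/2]$ with $e$, and put $\beta_\pm=\beta\pm\beta'$. Let $S_w$ be the reflection across $w^\perp$. For any choice of bases,
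\begin{equation}\label{qp}
q-p=\sum_i\ip{S_eY_i}{Y_i}=\sigma^2(m-2\sin^2\beta)+\tau^2(m-2\sin^2\beta')-2\sigma\tau\sum_i\ip{u_i}{S_ev_i}.
\end{equation}
Note that $1-\sin^2\beta-\sin^2\beta'=\cos\beta_+\cos\beta_-$ and $\sin^2\beta-\sin^2\beta'=\sin\beta_+\sin\beta_-$.

\emph{Case 1: $\cos\beta_+<-\frac1{4m}$.} Take $\sigma=\tau=1$. Since $\Pi\cap S_e\Pi'$ has dimension at least $m-1$, we can arrange that $\sum\ip{u_i}{S_ev_i}\ge m-1$. Also $\cos\beta_-\ge-\cos\beta_+$. Hence $p-q\ge-2\cos\beta_+\cos\beta_-\ge\frac1{8m^2}$. As $p\le4$, \eqref{flat} follows.

\emph{Case 2: $\cos\beta_+\ge-\frac1{4m}$.} Put $\nu''=-S_e\nu'=2\cos\beta'\,e-\nu'$ and $c=\cos\beta_--\ip\nu{\nu'}\ge0$. Then $\ip\nu{\nu''}=\cos\beta_++c\ge-\frac14$, so $|\nu+\nu''|\ge1$. Take any orthonormal basis $u_i$ of $\Pi$, and let
$$v_i=S_eS_{\nu+\nu''}u_i,\qquad\sigma=1+\epsilon,\qquad\tau=1-\epsilon,\qquad\epsilon=\frac{\sin^2\beta-\sin^2\beta'}{2m}.$$
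The map $S_eS_{\nu+\nu''}$ sends $\nu$ to $\nu'$, so the $v_i$ form a basis of $\Pi'$. Also $\sum\ip{u_i}{S_ev_i}=m-1+\ip\nu{\nu''}$. Expanding \eqref{qp} in $\epsilon$, and bounding the coefficient of $\epsilon^2$ by $4m$, we obtain
\begin{align*}
p-q&\ge2c+2\cos\beta_+(1-\cos\beta_-)+\tfrac1m\sin^2\beta_+\sin^2\beta_-\\
&\ge2c+(1-\cos\beta_-)\bigl(2\cos\beta_++\tfrac1m\sin^2\beta_+\bigr).
\end{align*}
The last factor is a concave function of $\cos\beta_+\in[-\frac1{4m},1]$, and it is at least $\frac1{4m}$ at both endpoints. Therefore
$$p-q\ge\frac{1-\ip\nu{\nu'}}{4m}=\frac{|\nu-\nu'|^2}{8m}.$$
On the other hand, $\nu+\nu''=2\cos\beta'\,e+(\nu-\nu')$. So $S_{\nu+\nu''}-S_e$ has operator norm at most $2|\nu-\nu'|$, and $|u_i-v_i|\le2|\nu-\nu'|$. Since $|\epsilon|\le|\nu-\nu'|/m$, we get $|Y_i|\le3|\nu-\nu'|$ and $p\le9m|\nu-\nu'|^2$. This proves \eqref{flat}.
\end{proof}

The following is the key estimate. The case $\chi\equiv1$ is condition \eqref{avg}. The cutoff is needed only for Theorem \ref{cpt2}.

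\begin{prop}\label{holder}
Given $\delta\in(0,1)$ and $K>0$, there are $\alpha=\alpha(m)\in(0,1)$ and $s=s(m,\delta,K)\ge1$ with the following property. Let $\chi:\Sigma\to[0,1]$ be smooth, and suppose that the $(m+2)\times(m+2)$ matrix function $\cN=sR_s(\chi\,\nu\otimes\nu)$ satisfies $\cN\le(1-\delta)I$. Let $\Delta\varphi=-\lambda\varphi$ with $\lambda\le K$ and $|\varphi|\le1$. Suppose that $|\varphi(x)-\varphi(y)|\le K'|x-y|$ whenever $\chi(x)<1$. Then
$$|\varphi(x)-\varphi(y)|\le C(m,\delta,K,K')\,|x-y|^\alpha\qquad\text{for all }x,y\in\Sigma .$$
\end{prop}

\begin{proof}
Let $\alpha=\gamma/4$. We will choose $\eta\in(0,1)$ and then $s$. In this proof $C$ depends only on $m,\delta,K$, and not on $\eta$ or $s$. We have $\cN\ge0$ and $\tr\cN\le1$, so $|\cN|\le1$. For $x\ne y$ in $\Sigma$, let $d=|x-y|$, $e=(x-y)/d$, and
$$F=\varphi(x)-\varphi(y),\qquad\Psi=\ip{\cN(x)e}e-\frac\delta8|\cN(x)|^2-\varphi(x)^2,\qquad H=F\,d^{-\alpha}\exp(-\eta\Psi).$$
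Then $|\Psi|\le2$. Since $\Sigma$ is compact and embedded, $H$ tends to zero at the diagonal. We must bound $\max H$, and may assume it is positive.

Let $(x,y)$ be a maximum point. There $2\ge F\ge\exp(-2)\,d^\alpha\max H$. So $d$ and $d/F$ are as small as we wish if $\max H$ is large. We show that this is impossible. In particular we may assume that $d\le1$, $d\le F$ and $\chi(x)=1$.

Apply Lemma \ref{frames} to $T_x\Sigma$ and $T_y\Sigma$, and let $X_i=(\sigma u_i,\tau v_i)$. For a function $f$ on $\Sigma\times\Sigma$ put
$$Df=\sum_i\nabla^2f(X_i,X_i),\qquad\Gamma(f)=\sum_i|X_if|^2 .$$
On functions of $x$ alone $D=\sigma^2\Delta$, and on functions of $y$ alone $D=\tau^2\Delta$. Write
$$\omega=\sqrt p/d,\qquad G^2=|\nabla\cN(x)|^2+|\nabla\varphi(x)|^2,\qquad t^2=1-\ip{\nu(x)}e^2 .$$

We have $X_i(x-y)=Y_i$, and $|\sigma-\tau|\le|Y_i|\le Cd(1+\omega)$. By minimality $D(x-y)=-m(\sigma^2x-\tau^2y)$, which has norm at most $Cd(1+\omega)$. Therefore
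\begin{equation}\label{Dd}
\begin{gathered}
D\log d=\frac{q-p}{d^2}+\frac{\ip e{D(x-y)}}d\le-\gamma\omega^2+C(1+\omega),\\
\Gamma(\log d)=\omega^2,\qquad\Gamma(e)+|De|\le C(1+\omega^2).
\end{gathered}
\end{equation}
Since $d\le F$, we also have
\begin{equation}\label{DF}
DF=-\lambda\tau^2F-\lambda(\sigma^2-\tau^2)\varphi(x)\ge-C(1+\omega)F .
\end{equation}

At $x$ we have $\Delta\cN=s(\cN-\nu\otimes\nu)$. Hence
$$\ip{(\Delta\cN)e}e\le s(t^2-\delta),\qquad\Delta|\cN|^2\ge2|\nabla\cN|^2-2s,\qquad\Delta\varphi^2\ge2|\nabla\varphi|^2-2K .$$
By \eqref{Dd}, the terms of $D\Psi$ in which $e$ is differentiated are at most $CG(1+\omega)+C(1+\omega^2)$. Using Young's inequality, we obtain
\begin{equation}\label{DPsi}
D\Psi\le\sigma^2\Bigl[s\Bigl(t^2-\frac{3\delta}4\Bigr)-\frac\delta5G^2\Bigr]+C(1+\omega^2),\qquad\Gamma(\Psi)\le C(1+\omega^2+G^2).
\end{equation}

At the maximum point, $\Gamma(\log F)=\Gamma(\alpha\log d+\eta\Psi)\le2\alpha^2\omega^2+2\eta^2\Gamma(\Psi)$, and
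$$0\ge D\log H=\frac{DF}F-\Gamma(\log F)-\alpha D\log d-\eta D\Psi .$$
Insert \eqref{Dd}--\eqref{DPsi} and use $\alpha\gamma-2\alpha^2=\gamma^2/8$. This gives
$$0\ge\Bigl(\frac{\gamma^2}8-C\eta\Bigr)\omega^2-C(1+\omega)+\eta\sigma^2\Bigl[s\Bigl(\frac{3\delta}4-t^2\Bigr)+\Bigl(\frac\delta5-C\eta\Bigr)G^2\Bigr].$$
Fix $\eta$ so small that $C\eta\le\min(\gamma^2/16,\delta/10)$ and $8\eta^2/\alpha^2\le\delta/8$. Then
\begin{equation}\label{second}
s\Bigl(\frac{3\delta}4-t^2\Bigr)+\frac\delta{10}G^2\le C_1,
\end{equation}
where $C_1$ depends only on $m,\delta,K$. Fix $s\ge1$ with $s>2C_1/\delta$.

It remains to bound $t$. Let $e^\top$ be the projection of $e$ to $T_x\Sigma$. The condition $\nabla_x\log H=0$ reads
$$\frac{\nabla\varphi(x)}F=\frac{\alpha e^\top}d+\eta\nabla_x\Psi,\qquad\text{where }|\nabla_x\Psi|\le\frac2d+CG .$$
So $\alpha|e^\top|\le2\eta+C(d+d/F)G$. Since $\ip ex=d/2$,
$$t^2=|e^\top|^2+\frac{d^2}4\le\frac\delta8+\frac{d^2}4+C\Bigl(d+\frac dF\Bigr)^2G^2 .$$
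If $\max H$ exceeds a constant depending only on $m,\delta,K,K'$, the right side is at most $\frac\delta4+\frac\delta{10s}G^2$. Then \eqref{second} gives $s\delta/2\le C_1$, a contradiction.
\end{proof}

We say that functions $\varphi_j$ on $\Sigma_j$ converge \emph{uniformly} to $\varphi\in C^0(\Sp)$ if $\max_{\Sigma_j}|\varphi_j-\varphi|\to0$. A H\"older function on a subset extends to $\Sp$ with the same H\"older constant. Hence a bounded sequence with a common H\"older constant has a uniformly convergent subsequence.

\begin{thm}\label{cpt1}
Let $\Sigma_j$ have limit $(\mu,N)$ with $|N|^2\le\theta<1$. Then $\mu=\rho\,dV$ with $\rho\in L^2$ and $\rho>0$ a.e., and $\int Lw\,d\mu=0$ for all $w\in H^2$. Let $\varphi_j$ be eigenfunctions of $\Sigma_j$ with $\max|\varphi_j|=1$, whose eigenvalues converge to $\lambda<\infty$. Then a subsequence converges uniformly to a nonzero $\varphi\in H^2\cap C^0$ with $L\varphi=-\lambda\varphi$.
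\end{thm}

\begin{proof}
The statements on $\mu$ are in Lemma \ref{density}. Let $K$ bound the eigenvalues, fix $0<\delta<1-\sqrt\theta$, and let $s$ be given by Proposition \ref{holder}. For a unit vector $\xi\in\R^{m+2}$, the tensor $h(v,v)=\ip\xi v^2$ satisfies $h:N\le\sqrt\theta$. Apply Proposition \ref{uniform} to a sufficiently fine finite net of such $\xi$. It shows that \eqref{avg} holds on $\Sigma_j$ for large $j$. By Proposition \ref{holder} with $\chi\equiv1$, a subsequence of $\varphi_j$ converges uniformly to a continuous function $\varphi\ne0$.

Let $v=(1+\lambda)(1-L)^{-1}\varphi\in H^2$. We must show that $v=\varphi$. Take $\psi,g,b\in C^\infty(\Sp)$, and put
$$f_j=(1-\Delta)(\psi-\varphi_j)\ \text{ on }\Sigma_j,\qquad f=(1-L)\psi-(1+\lambda)\varphi=(1-L)(\psi-v).$$
By \eqref{restr}, the $f_j$ are uniformly bounded and $f_j\mu_j\to f\mu$ weakly. Write $\psi-\varphi_j=R_1(f_j-b)+R_1b$. Lemma \ref{resolvent} gives
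$$\Bigl|\int g(\psi-\varphi_j)\,d\mu_j\Bigr|\le2\|g\|_{H^1}\|(f_j-b)\mu_j\|+\max|g|\int|b|\,d\mu_j .$$
Let $j\to\infty$, using Lemma \ref{growth}, and then let $b$ run through mollifications of the bounded function $f$. We obtain
$$\Bigl|\int g(\psi-\varphi)\,d\mu\Bigr|\le\max|g|\int|f|\,d\mu\le C\max|g|\,\|\rho\|_2\,\|\psi-v\|_{H^2}.$$
Letting $\psi\to v$ in $H^2$ shows that $(v-\varphi)\rho=0$. Hence $v=\varphi$ a.e.
\end{proof}

\begin{thm}\label{cpt2}
Let $\Sigma_j$ converge as varifolds, with multiplicity one, to a union $M$ of finitely many pairwise transverse closed embedded minimal hypersurfaces $M_i$. Let $\varphi_j$ be eigenfunctions of $\Sigma_j$ with $\max|\varphi_j|=1$, whose eigenvalues converge to $\lambda<\infty$. Then a subsequence converges uniformly to a continuous function $\varphi$ such that $\varphi|_M\ne0$, $\varphi|_{M_i}\in H^1(M_i)$, and $\int_M|\nabla\varphi|^2\le\lambda\int_M\varphi^2$.
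\end{thm}

\begin{proof}
Let $Z$ be the union of the pairwise intersections of the $M_i$. By the monotonicity formula, $\Sigma_j\to M$ in the Hausdorff distance. By Allard's regularity theorem \cite{All}, near each point of $M\setminus Z$ the hypersurfaces $\Sigma_j$ are eventually single graphs converging smoothly to $M$.

Let $K$ bound the eigenvalues, let $s$ be given by Proposition \ref{holder} with $\delta=1/2$, and put $t_0=1/(4s)$. Let $\chi:\Sp\to[0,1]$ be smooth and equal to $1$ near $Z$. By Lemma \ref{growth} and the maximum principle, $k_t\le C(m,t_0)$ for $t\ge t_0$. So, on $\Sigma_j$,
$$sR_s\chi=\int_0^\infty se^{-st}e^{t\Delta}\chi\,dt\le\frac14+C(m,t_0)\int_{\Sigma_j}\chi\,dS .$$
Since $Z$ has measure zero in $M$, we can choose $\chi$ so that the right side is at most $1/2$ for large $j$. Then $sR_s(\chi\,\nu\otimes\nu)\le I/2$. Smooth convergence away from $Z$ and interior gradient estimates give a constant $K'$, independent of $j$, such that $|\varphi_j(x)-\varphi_j(y)|\le K'|x-y|$ whenever $\chi(x)<1$.

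Proposition \ref{holder} now yields a uniformly convergent subsequence, whose limit has $\max_M|\varphi|=1$. Lower semicontinuity on compact subsets of $M\setminus Z$ gives $\int_{M\setminus Z}|\nabla\varphi|^2\le\lambda\int_M\varphi^2$. Finally, $\varphi$ is continuous and $Z\cap M_i$ is a finite union of smooth hypersurfaces of $M_i$, so $\varphi|_{M_i}\in H^1(M_i)$.
\end{proof}

We close by comparing these results with \eqref{JTZ}. By Howard's rolling theorem \cite{How}, the normal injectivity radius of $\Sigma$ is at least $\arctan(1/\Lambda)$. A sequence with bounded $\Lambda$ therefore subconverges smoothly to an embedded hypersurface, and its limit has $|N|=1$. So $\Lambda\to\infty$ along the sequences of Theorem \ref{spec}, and along those of Theorem \ref{desing} when $k\ge2$. On these sequences the right side of \eqref{JTZ}, like the bound of \cite{DSS}, tends to $m/2$. Under the hypotheses of Corollary \ref{equi} or Theorem \ref{desing}, the first eigenvalue is eventually equal to $m$.

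\begin{thebibliography}{99}
\bibitem{All} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).
\bibitem{BB} A. Barros, G. P. Bessa, \emph{Estimates of the first eigenvalue of minimal hypersurfaces of $\mathbb S^{n+1}$}, arXiv:math/0410493.
\bibitem{Chen} R. Chen, \emph{Yau's first eigenvalue conjecture for embedded minimal hypersurfaces with constant scalar curvature}, arXiv:2611.26893.
\bibitem{CLY} S. Y. Cheng, P. Li, S.-T. Yau, \emph{Heat equations on minimal submanifolds and their applications}, Amer. J. Math. 106 (1984).
\bibitem{CS} J. Choe, M. Soret, \emph{First eigenvalue of symmetric minimal surfaces in $\mathbb S^3$}, Indiana Univ. Math. J. 58 (2009).
\bibitem{CW} H. I. Choi, A. N. Wang, \emph{A first eigenvalue estimate for minimal hypersurfaces}, J. Differential Geom. 18 (1983).
\bibitem{CFM} D. Cordero-Erausquin, M. Fradelizi, B. Maurey, \emph{The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems}, J. Funct. Anal. 214 (2004).
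\bibitem{Cor} H. O. Cordes, \emph{\"Uber die erste Randwertaufgabe bei quasilinearen Differentialgleichungen zweiter Ordnung in mehr als zwei Variablen}, Math. Ann. 131 (1956).
\bibitem{DSS} J. A. J. Duncan, Y. Sire, J. Spruck, \emph{An improved eigenvalue estimate for embedded minimal hypersurfaces in the sphere}, arXiv:2308.12235.
\bibitem{How} R. Howard, \emph{Blaschke's rolling theorem for manifolds with boundary}, Manuscripta Math. 99 (1999).
\bibitem{Hui} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).
\bibitem{IL} H. Ishii, P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990).
\bibitem{JTZ} A. Jim\'enez, C. Tapia Chinchay, D. Zhou, \emph{A lower bound for the first eigenvalue of a minimal hypersurface in the sphere}, arXiv:2405.20545.
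\bibitem{KaW} N. Kapouleas, D. Wiygul, \emph{Minimal surfaces in the 3-sphere by desingularizing intersecting Clifford tori}, arXiv:1701.05658.
\bibitem{KuW} R. Kusner, P. Wang, \emph{Willmore stability of minimal surfaces in the $n$-sphere}, arXiv:2611.26238.
\bibitem{MNS} F. C. Marques, A. Neves, A. Song, \emph{Equidistribution of minimal hypersurfaces for generic metrics}, Invent. Math. 216 (2019).
\bibitem{Neel} R. W. Neel, \emph{A martingale approach to minimal surfaces}, J. Funct. Anal. 256 (2009).
\bibitem{Pig} A. Pigazzini, \emph{Yau's conjecture for the stacked Clifford tori of Wiygul}, arXiv:2609.07423.
\bibitem{Rei} R. C. Reilly, \emph{Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. 26 (1977).
\bibitem{SvH} Y. Shenfeld, R. van Handel, \emph{The extremals of Minkowski's quadratic inequality}, Duke Math. J. 171 (2022).
\bibitem{Tal} G. Talenti, \emph{Sopra una classe di equazioni ellittiche a coefficienti misurabili}, Ann. Mat. Pura Appl. 69 (1965).
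\bibitem{TY} Z. Tang, W. Yan, \emph{Isoparametric foliation and Yau conjecture on the first eigenvalue}, J. Differential Geom. 94 (2013).
\bibitem{Yau} S.-T. Yau, \emph{Problem section}, Seminar on Differential Geometry, Ann. of Math. Stud. 102, 1982, Problem 100.
\bibitem{Yu} J. Yu, \emph{On the first eigenvalue of embedded minimal hypersurfaces in the unit sphere}, arXiv:2606.10962.
\bibitem{Zhao} Y. Zhao, \emph{The first eigenvalue of embedded minimal hypersurfaces in the unit sphere}, arXiv:2603.20890.
\end{thebibliography}

\end{document}
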